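\documentclass[a4paper,12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\osc}{\mathop{\mathrm{osc}}}
\newcommand{\qed}{\hfill$\Box$\bigskip}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\begin{center}{\bf\large Uniform H\"older bounds for strongly competing systems\\ with different operators and measurable coefficients}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small \noindent{\bf Abstract}. We prove H\"older estimates, uniform in the competition rates, for parabolic and elliptic systems of Gross-Pitaevskii and Lotka-Volterra type in which each component has its own divergence form operator with bounded measurable coefficients. The dimension and the number of components are arbitrary, and the solutions need not minimize an energy. The main step is a bound for the mass which one component loses to another. It follows from the local maximum principle, the Harnack inequality and a covering argument, and uses no monotonicity formula.}

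\section{Introduction and Main Results}

In this paper we show that the De Giorgi-Nash-Moser estimate is stable under arbitrarily strong competition between solutions of different equations. We consider the system
\begin{equation}\label{main}
\partial_t u_i-\dv(A_i(x,t)\nabla u_i)=f_i-\sum_{j\ne i}b_{ij}(x,t)\,|u_i|^{p-1}u_i\,|u_j|^q,\qquad i=1,\dots,k,
\end{equation}
where $x\in\R^n$, $n\ge1$. Elliptic systems are included, as the case in which nothing depends on $t$. The matrices $A_i$ are measurable, not necessarily symmetric, and
$$
A_i\xi\cdot\xi\ge\Lambda^{-1}|\xi|^2,\qquad |A_i\xi|\le\Lambda|\xi|\qquad\mbox{for all }\xi\in\R^n.
$$
No relation between them is assumed. The $f_i$ are bounded functions, which in applications stand for reaction terms evaluated on the solution. The coefficients $b_{ij}$ are measurable, and we assume that
\begin{equation}\label{hyp}
\beta_{ij}\le b_{ij}(x,t)\le K\beta_{ij},\qquad 0<p\le q,\qquad p+q\ge1,
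\end{equation}
for some numbers $\beta_{ij}=\beta_{ji}\ge0$, the competition rates. Thus $b_{ij}$ and $b_{ji}$ are comparable but need not be equal. The choice $p=q=1$ gives the Lotka-Volterra system and $p=1$, $q=2$ the Gross-Pitaevskii system. All the variational couplings $q=p+1$ are allowed.

When $\beta_{ij}\to\infty$ the components separate and free boundaries appear. The study of this limit starts from a modulus of continuity which does not depend on the rates. The known estimates of this kind fall into three groups.
\begin{enumerate}
\item {\it The Laplacian.} Uniform H\"older bounds were proved by Conti, Terracini and Verzini \cite{CTV} for Lotka-Volterra systems. For Gross-Pitaevskii systems, Caffarelli and Lin \cite{CL} treated minimizers, Wei and Weth \cite{WW} proved equicontinuity in the plane, and Noris, Tavares, Terracini and Verzini \cite{NTTV} obtained H\"older bounds without minimality; see also \cite{STTZ}. Lipschitz bounds are due to Soave and Zilio \cite{SZ}, and parabolic H\"older bounds to Dancer, Wang and Zhang \cite{DWZ1}.
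\item {\it Other regular operators.} Dias and Tavares \cite{DT} treated variational elliptic systems with a smooth matrix $A(x)$ common to all equations. The work closest to ours is that of Soave and Terracini \cite{ST}, who proved uniform H\"older bounds for elliptic systems with different {\it constant} matrices $A_i$.
\item {\it Symmetric Lotka-Volterra coupling with a common operator.} Here the equations can be subtracted, so that $u_i-\sum_{j\ne i}u_j$ is a supersolution. Arguments of De Giorgi type then apply, as in Caffarelli, Karakhanyan and Lin \cite{CKL} and, for a Pucci operator, Quitalo \cite{Q}.
\end{enumerate}

The H\"older and Lipschitz bounds for general solutions in the first two groups rest on monotonicity formulas of Alt-Caffarelli-Friedman or Almgren type, which need regular coefficients. The cancellation used in the third group is lost when the operators differ or $p\ne q$. To our knowledge it has remained open whether uniform ellipticity alone gives a uniform modulus of continuity, even for two stationary Gross-Pitaevskii equations with the same measurable matrix. We answer this question in the affirmative.

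For $X=(x,t)$ we write $Q_r(X)=B_r(x)\times(t-r^2,t+r^2)$, and $Q_r=Q_r(0)$. These cylinders are the balls of the distance $d(X,Y)=\max\{|x-y|,|t-s|^{1/2}\}$, $Y=(y,s)$, and H\"older norms refer to this distance.

\begin{theo}\label{t1} Assume \eqref{hyp}.

(i) There exists $\alpha>0$, depending only on $n$ and $\Lambda$, such that every bounded weak solution of \eqref{main} in $Q_1$ satisfies
$$
\|u\|_{C^\alpha(Q_{1/2})}\le C\left(\|u\|_{L^\infty}+\|f\|_{L^\infty}\right).
$$
The constant $C$ depends only on $n,\Lambda,p,q,k,K$, and not on the $\beta_{ij}$.

(ii) Let $\Omega\subset\R^n$ be a bounded open set such that $|B_r(x)\setminus\Omega|\ge\vartheta|B_r|$ for some $\vartheta>0$ and all $x\in\partial\Omega$, $r\le1$. If $u$ is a bounded weak solution in $\Omega\times(-1,1)$ with $u_i\in L^2(-1,1;H^1_0(\Omega))$, then the same estimate holds in $\overline\Omega\times(-1/4,1/4)$, with $\alpha$ and $C$ depending also on $\vartheta$.
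\end{theo}

Both the condition $p\le q$ and the comparability of $b_{ij}$ and $b_{ji}$ are needed. At the end of the paper we show that without either of them equicontinuity fails, already for the heat operator. We make no such claim for the condition $p+q\ge1$.

The exponent $\alpha$ is small, as it must be for a single equation with measurable coefficients, so Theorem \ref{t1} does not contain the sharper bounds known for the Laplacian. When the operators differ, Lipschitz bounds are not to be expected even for constant matrices, in view of the recent four-dimensional examples of Fern\'andez-Real \cite{FR} for the associated two-phase equation.

Our second result concerns the limit.

\begin{theo}\label{t2} Let $u^m$ be uniformly bounded nonnegative solutions of \eqref{main}--\eqref{hyp} in $Q_1$, with fixed $A_i,p,q,K$. Assume that $|f_i^m|\le Ku_i^m$, and that $\beta^m_{ij}\to\infty$ for all $i\ne j$. Then along a subsequence $u^m\to u$ locally uniformly, $\nabla u^m\to\nabla u$ in $L^2_{loc}$, and $f^m\to f$ weakly-$*$ in $L^\infty$. The limit satisfies $u_iu_j\equiv0$ for $i\ne j$, and
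$$
\partial_tu_i-\dv(A_i\nabla u_i)=f_i
$$
in every open set in which all $u_j$, $j\ne i$, vanish.
\end{theo}

The equation thus holds in $\{u_i>0\}$, and also across any part of the zero set of $u_i$ which the other components do not reach. In the stationary case the strong maximum principle then shows that each interior point of the domain which lies on $\partial\{u_i>0\}$ also lies on $\partial\{u_j>0\}$ for some $j\ne i$. For the Gross-Pitaevskii system with the Laplacian this was proved in \cite{DWZ2}.

Both theorems follow from two estimates for a pair of {\it inequalities}. We set $P_iw=\partial_tw-\dv(A_i\nabla w)$ and consider
\begin{equation}\label{pair}
P_1u+\beta u^pv^q\le F,\qquad P_2v+\beta v^pu^q\le F,
\end{equation}
where $\beta,F\ge0$ are constants and $p,q$ are as in \eqref{hyp}. The functions $u,v$ are nonnegative, bounded and continuous, their spatial gradients are in $L^2_{loc}$, and \eqref{pair} holds in the sense of distributions. The constants $C$ in the next two statements depend only on $n,\Lambda,p,q$.

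\begin{prop}\label{p1} (interaction estimate) If \eqref{pair} holds in $Q_4$, then
$$
\int_{Q_1}\beta u^pv^q\le C\Big(\sup_{Q_4}u+F\Big)^{1/2}\Big(\sup_{Q_4}v+F\Big)^{1/2}.
$$
\end{prop}

\begin{prop}\label{p2} (Morrey estimate) There exists $\alpha_1\in(0,1)$, depending only on $n$ and $\Lambda$, such that if \eqref{pair} holds in $Q_1$, then
$$
\int_{Q_\rho}\beta u^pv^q\le C\rho^{\,n+\alpha_1}\Big(\sup_{Q_1}u+\sup_{Q_1}v+F\Big)\qquad\mbox{for all }\rho\le1/4.
$$
\end{prop}

Testing the first inequality in \eqref{pair} bounds the integral in Proposition \ref{p1} by $C(\sup u+F)$. The gain is the factor which is small with $v$. It excludes the main threat to equicontinuity, namely a component of negligible size which, because $\beta$ is large, still forces another one to vanish on a thin set.

Some elements of the proof have precedents. Sirakov \cite{S} obtained uniform bounds for equations with quadratic growth in the gradient by passing to two one-sided inequalities, and applying a growth lemma and the two halves of the Harnack inequality to them separately. We treat \eqref{pair} in the same way. The alternative in the proof of Proposition~\ref{p2} is of the kind used in \cite{CKL}, \cite{Q}. The critical radius in the proof of Proposition~\ref{p1} is analogous to the one used by Shen \cite{Sh} for Schr\"odinger operators.

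\section{Proofs}

We first list the classical estimates we need; see \cite{M}, \cite{T}, \cite{LSU}. Let $P$ be one of the operators $P_i$, and let $w\ge0$ be a bounded continuous weak subsolution, $Pw\le F$, in the largest cylinder which appears in the estimate. We set
$$
\mu_w=2F-Pw.
$$
This is a Radon measure, and $\mu_w\ge F\,dx\,dt$. For the pair \eqref{pair} we have
\begin{equation}\label{mu}
\mu_u\ge(F+\beta u^pv^q)\,dx\,dt,\qquad \mu_v\ge(F+\beta v^pu^q)\,dx\,dt.
\end{equation}
Testing $\mu_w$ with a cut-off function and using the Caccioppoli inequality gives
\begin{equation}\label{mass}
\mu_w(Q_r)\le Cr^n\Big(\sup_{Q_{2r}}w+Fr^2\Big).
\end{equation}
The local maximum principle states that
\begin{equation}\label{lmp}
\sup_{Q_r}w\le C\Big(r^{-n-2}\int_{Q_{2r}}w+Fr^2\Big).
\end{equation}
Let $Q_r^-=B_r\times(-3r^2,-2r^2)$. The growth lemma states that if $w\le M$ in $Q_{4r}$ and $|\{w\le M/2\}\cap Q_r^-|\ge\vartheta|Q_r^-|$, then
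\begin{equation}\label{gl}
\sup_{Q_r}w\le(1-c)M+CFr^2.
\end{equation}
It is the weak Harnack inequality for $M-w+F(t+16r^2)$. The constants in \eqref{mass}--\eqref{gl} depend only on $n$ and $\Lambda$, except that $c>0$ depends also on $\vartheta$.

For the pair \eqref{pair} we use the notation
$$
U(X,r)=\sup_{Q_r(X)}u+Fr^2,\qquad V(X,r)=\sup_{Q_r(X)}v+Fr^2,\qquad G=\sqrt{UV},
$$
and we omit $X$ when it is the origin. These functions are continuous and nondecreasing in $r$. The rescaling $(x,t)\to(rx,r^2t)$ preserves \eqref{pair} and $\Lambda$, and replaces $\beta$, $F$ by $\beta r^2$, $Fr^2$.
\bigskip

\noindent{\it Proof of Theorem \ref{t1}}. Let $F=\max_i\|f_i\|_{L^\infty}$ and $N=\|u\|_{L^\infty}+F$, and let $g_i$ be the right-hand side of \eqref{main}. In case (i) we set $\Omega=B_1$. In case (ii) we extend $u_i$ and $g_i$ by zero, and $A_i$ by the identity, for $x\notin\Omega$. Since $g_i$ is bounded, $u_i$ is continuous, in case (ii) also across the lateral boundary \cite[Chapter III, \S10]{LSU}.

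We test the $i$-th equation with $\zeta u_i/\sqrt{u_i^2+\varepsilon}$, where $\zeta\ge0$ is smooth with compact support in $Q_1$ in case (i), and in $\R^n\times(-1,1)$ in case (ii). Dropping the nonnegative term which is quadratic in $\nabla u_i$ and letting $\varepsilon\to0$, we obtain Kato's inequality
$$
P_i|u_i|+\sum_{j\ne i}b_{ij}|u_i|^p|u_j|^q\le F.
$$
Since $\beta_{ij}=\beta_{ji}$, each pair $(|u_i|,|u_j|)$ satisfies \eqref{pair} with $\beta=\beta_{ij}$. Also $|g_i|\le F+K\sum_{j\ne i}\beta_{ij}|u_i|^p|u_j|^q$. So Proposition \ref{p2}, rescaled to $Q_{1/4}(Y)$, gives
\begin{equation}\label{morrey}
\int_{Q_\rho(Y)}|g_i|\le CN\rho^{\,n+\alpha_1}\qquad\mbox{for }\rho\le1/16.
\end{equation}
Here $Y\in Q_{3/4}$ in case (i), and $Y\in\R^n\times(-9/16,9/16)$ in case (ii).

The rest of the proof is linear. Let $X$ be a point of the set on which the estimate is claimed, and let $r\le1/32$. Let $z$ solve $P_iz=g_i$ in $Q_r(X)\cap(\Omega\times\R)$ with zero initial and lateral data, and extend $z$ by zero. By Aronson's Gaussian upper bound \cite{A}, the fundamental solution of $P_i$ is at most $C\,d(Y,Z)^{-n}$. The comparison principle and \eqref{morrey}, summed over dyadic shells around $Y$, yield
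$$
|z(Y)|\le C\int_{Q_r(X)}\frac{|g_i(Z)|}{d(Y,Z)^n}\,dZ\le CNr^{\alpha_1},\qquad Y\in Q_r(X).
$$
The function $h=u_i-z$ solves $P_ih=0$ in $Q_r(X)\cap(\Omega\times\R)$ and vanishes in the rest of $Q_r(X)$. By the interior and boundary De Giorgi-Nash-Moser estimates,
$$
\osc_{Q_\rho(X)}h\le C(\rho/r)^{\alpha_0}\osc_{Q_r(X)}h\qquad\mbox{for }\rho\le r,
$$
where $\alpha_0>0$ depends on $n,\Lambda$, and in case (ii) on $\vartheta$. (The boundary estimate follows by iterating \eqref{gl} for $|h|$.) Hence
$$
\osc_{Q_\rho(X)}u_i\le C(\rho/r)^{\alpha_0}\osc_{Q_r(X)}u_i+CNr^{\alpha_1}.
$$
Fix $0<\alpha<\min\{\alpha_0,\alpha_1\}$, and then $\theta\in(0,1)$ with $C\theta^{\alpha_0}\le\theta^\alpha/2$. Iterating the last inequality with $\rho=\theta r$ gives $\osc_{Q_\rho(X)}u_i\le CN\rho^\alpha$ for all $\rho\le1/32$.\qed

\noindent{\it Proof of Theorem \ref{t2}}. By Theorem \ref{t1} we can pass to a subsequence for which $u^m$ converges locally uniformly and $f^m$ converges weakly-$*$. By \eqref{mu} and \eqref{mass} the functions $\beta_{ij}^m(u_i^m)^p(u_j^m)^q$ are bounded in $L^1_{loc}$. Hence $u_iu_j\equiv0$, and $P_iu_i^m$ is bounded in $L^1_{loc}$. Testing the equation for $u_i^m-u_i^{m'}$ with $\zeta^2(u_i^m-u_i^{m'})$, where $\zeta$ is a cut-off function, we see that $\nabla u_i^m$ is a Cauchy sequence in $L^2_{loc}$.

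Set $w_i^m=e^{-K(t+1)}u_i^m$. Since $|f_i^m|\le Ku_i^m$ and $p+q\ge1$, each pair $(w_i^m,w_j^m)$ satisfies \eqref{pair} with $\beta=\beta_{ij}^m$ and $F=0$. Suppose all $u_j$, $j\ne i$, vanish in a cylinder $Q_{4r}(X)\Subset Q_1$. By Proposition \ref{p1},
$$
\int_{Q_r(X)}b_{ij}^m(u_i^m)^p(u_j^m)^q\le Cr^n\Big(\sup_{Q_{4r}(X)}u_i^m\;\sup_{Q_{4r}(X)}u_j^m\Big)^{1/2}\to0.
$$
So $P_iu_i=f_i$ in $Q_r(X)$.\qed

\noindent{\it Proof of Proposition \ref{p2}, given Proposition \ref{p1}}. Let $N=\sup_{Q_1}u+\sup_{Q_1}v+F$. After rescaling, Proposition \ref{p1} gives
\begin{equation}\label{scaled}
\int_{Q_{r/4}}\beta u^pv^q\le Cr^nG(r),\qquad r\le1.
\end{equation}
We call a radius $r=4^{-j}$, $j\ge0$, {\it good} if at least one of the sets $\{u\le U(r)/2\}$, $\{v\le V(r)/2\}$ occupies a quarter or more of $Q^-_{r/4}$.

Suppose $r$ is good, say because of the first set. By \eqref{gl} and the definition of $U$,
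$$
U(r/4)\le(1-c)U(r)+CFr^2,\qquad U(r/4)\le U(r)-\tfrac{15}{16}Fr^2.
$$
A convex combination of these inequalities eliminates $F$. Since $V$ is nondecreasing, we get $G(r/4)\le4^{-\alpha_1}G(r)$ for some $\alpha_1=\alpha_1(n,\Lambda)\in(0,1)$.

Let $r_0$ be the largest radius $4^{-j}$ which is not good, and set $r_0=0$ if there is none. Then $G(r)\le Nr^{\alpha_1}$ for all $r=4^{-j}\ge r_0$. Together with \eqref{scaled} this proves the proposition for $\rho>r_0$.

Now let $r_0>0$, and write $U_0=U(r_0)$, $V_0=V(r_0)$. On at least half of $Q^-_{r_0/4}\subset Q_{r_0/2}$ we have both $u>U_0/2$ and $v>V_0/2$. By \eqref{mu} and \eqref{mass},
$$
\beta r_0^2\,U_0^pV_0^q\le CU_0,\qquad \beta r_0^2\,V_0^pU_0^q\le CV_0.
$$
If $U_0\le V_0$ we use the first inequality. If $V_0\le U_0$ we use the second, together with $U_0^pV_0^q\le V_0^pU_0^q$. In both cases
$$
\beta u^pv^q\le\beta U_0^pV_0^q\le Cr_0^{-2}\min\{U_0,V_0\}\le CNr_0^{\alpha_1-2}\qquad\mbox{in }Q_{r_0}.
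$$
Integration over $Q_\rho$ proves the proposition for $\rho\le r_0$.\qed

It remains to prove Proposition \ref{p1}, for which we need two lemmas. The first says that a subsolution of moderate growth which loses little mass is bounded below on most of a cylinder. The growth hypothesis compensates for the time lag in the Harnack inequality.

\begin{lemma}\label{l1} There exist $R\ge10$ and $c_0,C>0$, depending only on $n$ and $\Lambda$, with the following property. Let $w\ge0$ be continuous, with $Pw\le F$ in a neighbourhood of $\overline{Q_R}$, and assume
$$
\sup_{Q_1}w+F=1,\qquad \sup_{Q_R}w\le R^8.
$$
Then $|\{w<c_0\}\cap Q_2|\le C\mu_w(Q_R)$.
\end{lemma}

\noindent{\it Proof}. Since $\mu_w(Q_R)\ge F|Q_R|$, we may assume $F\le F_0$, where the constant $F_0\in(0,1/22)$ will be chosen after $R$.

We claim that if $R$ is large, then $w(x_1,-9)>1/4$ for some $x_1\in B_{R-1}$. If not, the function $z=(w-1/4-F(t+9))^+$ vanishes on $B_{R-1}\times\{-9\}$, and satisfies $Pz\le0$ and $z\le R^8$ in $B_R\times(-9,4)$. Let $\psi(x)=(e^{-|x|}-e^{1-R})^+$. This function vanishes outside $B_{R-1}$, and $|\nabla\psi|\le\psi+e^{1-R}$. The energy inequality gives
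$$
\frac{d}{dt}\int z^2\psi^2\,dx\le C\int z^2|\nabla\psi|^2\,dx\le C\int z^2\psi^2\,dx+CR^{n+16}e^{-2R},
$$
with $C$ independent of $R$. Since $\psi\ge e^{-2}-e^{-9}$ in $B_2$, Gronwall's lemma and \eqref{lmp} yield $\sup_{Q_1}z\le CR^{n/2+8}e^{-R}$. We fix $R$ so that the last quantity is at most $1/4$. Then $\sup_{Q_1}w+F\le1/2+11F<1$, a contradiction which proves the claim.

Let $h$ be the continuous solution of $Ph=2F$ in $Q_R$ which equals $w$ on the parabolic boundary. By comparison $h\ge w\ge0$. Moser's Harnack inequality for the nonnegative solution $h+2F(R^2-t)$ of the homogeneous equation gives
$$
1/4<h(x_1,-9)\le C\Big(\inf_{Q_2}h+F\Big).
$$
So if $F_0$ is small, then $h\ge2c_0$ in $Q_2$ for some $c_0=c_0(n,\Lambda)>0$.

The function $h-w\ge0$ vanishes on the parabolic boundary, and $P(h-w)=\mu_w$. We test this equation, after the usual averaging in time, with $\phi(h-w)$, where $\phi$ is smooth and nondecreasing, $0\le\phi\le1$, and $\phi=0$ near zero. We drop the nonnegative gradient term and let $\phi$ increase to $1$ on $(0,\infty)$. This gives
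$$
\int_{B_R}(h-w)(x,t)\,dx\le\mu_w(Q_R)\qquad\mbox{for }|t|<4.
$$
The lemma follows, since $h-w>c_0$ on $\{w<c_0\}\cap Q_2$.\qed

From now on $R$ is the constant from Lemma \ref{l1}. The second lemma says that at a scale where the competition is strong and $G$ grows moderately, both components lose mass in proportion to their size, unless one of them is dominated by the source $F$.

\begin{lemma}\label{l2} Let \eqref{pair} hold in a neighbourhood of $\overline{Q_{Rr}}$, with $F>0$. Let $0<\ell\le r$, and assume
$$
\beta r^2G(r)^{p+q-1}\ge1,\qquad G(\rho)\le(\rho/r)^4G(r)\quad\mbox{for }\ \ell\le\rho\le Rr.
$$
Then, with a constant $C_*=C_*(n,\Lambda,p,q)$, at least one of the following holds:
$$
r^nG(r)\le C_*\big(\mu_u(Q_{Rr})\,\mu_v(Q_{Rr})\big)^{1/2},\qquad\quad \min\{U(\ell),V(\ell)\}\le C_*F\ell^2.
$$
\end{lemma}

\noindent{\it Proof}. By rescaling we may take $r=1$. Write $U_1=U(1)$, $V_1=V(1)$. As $U$ and $V$ are nondecreasing, the growth hypothesis implies
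$$
U(\rho)\le\rho^8U_1,\qquad V(\rho)\le\rho^8V_1\qquad\mbox{for }1\le\rho\le R.
$$
Let $\delta>0$ be a small constant, to be fixed below. If $\mu_u(Q_R)\ge\delta U_1$ and $\mu_v(Q_R)\ge\delta V_1$, the first alternative holds. Since the statement is symmetric in $u$ and $v$, we may thus assume $\mu_u(Q_R)<\delta U_1$. By Lemma \ref{l1} applied to $u/U_1$,
\begin{equation}\label{most}
u\ge c_0U_1\quad\mbox{in $Q_2$, outside a set of measure at most }C\delta.
\end{equation}

By \eqref{lmp} we have $V_1\le C_1(\int_{Q_2}v+F)$, with $C_1=C_1(n,\Lambda)$. We claim that
\begin{equation}\label{small}
V_1\le2C_1F.
\end{equation}
Otherwise $\int_{Q_2}v\ge V_1/(2C_1)$. Since $v\le2^8V_1$ in $Q_2$, there is then $c_1=c_1(n,\Lambda)>0$ such that $v\ge c_1V_1$ on a subset of $Q_2$ of measure at least $c_1$. If $\delta$ is small, by \eqref{most} we have both $u\ge c_0U_1$ and $v\ge c_1V_1$ on a set of measure at least $c_1/2$. So \eqref{mu} and \eqref{mass} give
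$$
\beta U_1^pV_1^q\le C\mu_u(Q_2)\le C\delta U_1,\qquad \beta V_1^pU_1^q\le C\mu_v(Q_2)\le CV(4)\le CV_1.
$$
Multiplying these inequalities we get $\big(\beta G(1)^{p+q-1}\big)^2\le C\delta$. For small $\delta$ this contradicts the hypothesis, and \eqref{small} is proved.

Fix $\rho_0\in(0,1)$ such that $\rho_0^6<c_0/(2C_1)$. If $\delta$ is small, then \eqref{most} implies $U(\rho_0)\ge c_0U_1$. By \eqref{small} we have $V(\rho_0)\ge F\rho_0^2\ge\rho_0^2V_1/(2C_1)$. Hence $G(\rho_0)>\rho_0^4G(1)$, and the growth hypothesis forces $\ell>\rho_0$. Therefore $V(\ell)\le V_1\le2C_1\rho_0^{-2}F\ell^2$, which is the second alternative.\qed

\noindent{\it Proof of Proposition \ref{p1}}. We may assume $\beta>0$, and also $F>0$, since the case $F=0$ follows by letting $F\to0$. Set
$$
G_0=\Big(\sup_{Q_4}u+F\Big)^{1/2}\Big(\sup_{Q_4}v+F\Big)^{1/2}.
$$
Then $F\le G_0$, and by \eqref{mass}
\begin{equation}\label{total}
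\big(\mu_u(Q_2)\,\mu_v(Q_2)\big)^{1/2}\le CG_0.
\end{equation}
Where $u\ge v$ we have $u^pv^q\le v^pu^q$. So by \eqref{mu} the integral of $\beta u^pv^q$ over $Q_1\cap\{u\ge v\}$ is at most $\min\{\mu_u(Q_1),\mu_v(Q_1)\}\le CG_0$. It remains to bound $\nu(Q_1)$, where
$$
\nu=\beta u^pv^q\,\chi_{\{u<v\}}\,dx\,dt.
$$

{\it Step 1. The critical radius.} For $X\in\overline{Q_1}$ the function $\rho\mapsto\beta\rho^2G(X,\rho)^{p+q-1}$ is continuous and increasing, and tends to zero with $\rho$. Let $\ell_X$ be the largest $\rho\in(0,1]$ at which it is at most $1$. We set
$$
E(X)=\frac{\min\{U(X,\ell_X),V(X,\ell_X)\}}{\ell_X^2},\qquad D(X)=\frac{G(X,\ell_X)}{\ell_X^2}.
$$
Then $E(X)\le D(X)$, and
\begin{equation}\label{crit}
D(X)=\beta\,G(X,\ell_X)^{p+q}\qquad\mbox{if }\ \ell_X<1.
\end{equation}
We claim that
$$
\nu\big(Q_{\ell_X/2}(X)\big)\le C\ell_X^{n+2}E(X).
$$
To see this, let $U,V,G$ be evaluated at $(X,\ell_X)$. If $U\le V$ the claim follows from $\nu\le\mu_u$ and \eqref{mass}. If $V\le U$, then $V\le G$, and the density of $\nu$ in this cylinder is at most $\beta V^{p+q}\le\beta G^{p+q-1}V\le V/\ell_X^2$.

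By compactness and Vitali's lemma there is a finite set $\mathcal{X}\subset\overline{Q_1}$ such that the cylinders $Q_{\ell_X/6}(X)$, $X\in\mathcal{X}$, are disjoint and the cylinders $Q_{\ell_X/2}(X)$ cover $\overline{Q_1}$. Thus
\begin{equation}\label{sum}
\nu(Q_1)\le C\sum_{X\in\mathcal{X}}\ell_X^{n+2}E(X),\qquad\quad \sum_{X\in\mathcal{X}}\ell_X^{n+2}\le C.
\end{equation}

{\it Step 2. A larger radius with moderate growth.} For $X\in\mathcal{X}$ let $r_X$ be a point where $\rho^{-4}G(X,\rho)$ attains its maximum over $[\ell_X,1]$. Then
\begin{equation}\label{growth}
G(X,\rho)\le(\rho/r_X)^4\,G(X,r_X)\qquad\mbox{for }\ \ell_X\le\rho\le1.
\end{equation}
Let $T_X=G(X,r_X)/G(X,\ell_X)$. By \eqref{growth} we have $T_X\ge(r_X/\ell_X)^4\ge1$, so
\begin{equation}\label{gain}
D(X)=\frac{(r_X/\ell_X)^2}{T_X}\,\frac{G(X,r_X)}{r_X^2}\le T_X^{-1/2}\,\frac{G(X,r_X)}{r_X^2}.
\end{equation}
If $r_X>1/(3R)$, then \eqref{gain} gives $E(X)\le CG_0$. The same bound holds if $E(X)\le C_*F$. By \eqref{sum}, the points of these two kinds contribute at most $CG_0$.

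Let $\mathcal{X}'$ be the set of the remaining points. For $X\in\mathcal{X}'$ we have $\ell_X\le r_X\le1/(3R)$. Hence \eqref{crit} holds, and $\beta r_X^2G(X,r_X)^{p+q-1}\ge1$. By \eqref{growth} we can apply Lemma \ref{l2} at $X$, and its second alternative is excluded. Therefore
\begin{equation}\label{charge}
r_X^nG(X,r_X)\le C_*\Big(\mu_u\big(Q_{Rr_X}(X)\big)\,\mu_v\big(Q_{Rr_X}(X)\big)\Big)^{1/2}.
\end{equation}

{\it Step 3. Summation.} The cylinders in \eqref{charge} may overlap without bound, so we sort them by the size of $T_X$. For $j\ge0$ let
$$
\mathcal{X}_j=\{X\in\mathcal{X}':\ 2^j\le T_X<2^{j+1}\}.
$$
We go through $\mathcal{X}_j$ in the order of decreasing $r_X$, and select a point whenever its cylinder $Q_{Rr_X}(X)$ is disjoint from those already selected. Let $\mathcal{Y}_j$ be the set of selected points. To each $X\in\mathcal{X}_j$ we can assign a point $Y=\pi(X)\in\mathcal{Y}_j$ such that $r_X\le r_Y$ and $Q_{Rr_X}(X)$ meets $Q_{Rr_Y}(Y)$. Then $Q_{r_X}(X)\subset Q_{3Rr_Y}(Y)$. Since $3Rr_Y\le1$ and $T_Y\le2T_X$, it follows from \eqref{growth} that
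$$
G(X,\ell_X)=\frac{G(X,r_X)}{T_X}\le\frac{G(Y,3Rr_Y)}{T_X}\le2(3R)^4\,\frac{G(Y,r_Y)}{T_Y}=2(3R)^4\,G(Y,\ell_Y).
$$
By \eqref{crit} this implies $D(X)\le CD(Y)$.

The cylinders $Q_{\ell_X/6}(X)$ with $\pi(X)=Y$ are disjoint and lie in $Q_{3Rr_Y}(Y)$. Using \eqref{gain} at $Y$, we obtain
$$
\sum_{\pi(X)=Y}\ell_X^{n+2}E(X)\le Cr_Y^{n+2}D(Y)\le C\,2^{-j/2}\,r_Y^nG(Y,r_Y).
$$
The cylinders $Q_{Rr_Y}(Y)$, $Y\in\mathcal{Y}_j$, are disjoint and lie in $Q_2$. So \eqref{charge}, the Cauchy-Schwarz inequality and \eqref{total} give
$$
\sum_{X\in\mathcal{X}_j}\ell_X^{n+2}E(X)\le C\,2^{-j/2}\big(\mu_u(Q_2)\,\mu_v(Q_2)\big)^{1/2}\le C\,2^{-j/2}G_0.
$$
We sum over $j$ and conclude by \eqref{sum} that $\nu(Q_1)\le CG_0$.\qed

We end with the examples announced after Theorem \ref{t1}. Take $\varphi\in C_c^\infty(\R^{n+1})$ with $\varphi\ge0$, $\varphi\not\equiv0$. Let $\Phi$ be the bounded solution of $\partial_t\Phi-\Delta\Phi=-\varphi^q$ which equals $1$ for large negative $t$. It is classical and not constant, and $1/2\le\Phi\le1$ if $\varphi$ is small. With $\Psi=\varphi\,\Phi^{-p/q}$ we have $\partial_t\Phi-\Delta\Phi=-\Phi^p\Psi^q$. For $\varepsilon,\tau\in(0,1)$ set
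$$
u_1=\Phi(x/\varepsilon,t/\varepsilon^2),\qquad u_2=\tau\,\Psi(x/\varepsilon,t/\varepsilon^2),\qquad b_{12}=\varepsilon^{-2}\tau^{-q}.
$$
For any constant $b_{21}\ge0$ these functions solve \eqref{main} with $k=2$, $A_1=A_2=I$, $f_1=0$, and
$$
|f_2|\le C\big(\tau\varepsilon^{-2}+b_{21}\tau^p\big).
$$
If $p>q$ we take $b_{21}=b_{12}$. If $p\le q$ we take $b_{21}=1$, so that the two coefficients are not comparable. In both cases $f_2\to0$ uniformly as $\varepsilon\to0$, provided $\tau=\tau(\varepsilon)$ tends to zero fast enough. The solutions stay bounded, but the functions $u_1$ are not equicontinuous at the origin. For $n\ge3$ the same construction with $\varphi=\varphi(x)$ and the Newtonian potential gives stationary examples.

\end{document}
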